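# Finitely generated metabelian groups need not be stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented metabelian group that is not Hilbert–Schmidt stable. We also construct an algebraic $\mathbb Z^2$-action with the descending chain condition whose periodic measures are not dense. This answers a question of Levit and Vigdorovich, and rank two is the least possible. Finally, we construct a finitely generated, subgroup separable, metabelian group that is not permutation stable. This answers a question of Levit and Lubotzky and a question of Becker, Lubotzky and Thom. All three examples come from one system of local equations. It has an exact solution, but any sufficiently accurate periodic approximate solution would make $\sqrt2$ a torsion point of $\mathbb R/\mathbb Z$.

## 1. Introduction

### The problems

Give the unitary group $\mathrm U(n)$ the normalized Hilbert–Schmidt metric $d$. A sequence of maps $\pi_k:G\to \mathrm U(n_k)$ is an *almost homomorphism* if $d(\pi_k(gh),\pi_k(g)\pi_k(h))\to0$ for all $g,h\in G$. The group $G$ is *Hilbert–Schmidt stable* (HS-stable) if for every almost homomorphism there are homomorphisms $\rho_k:G\to\mathrm U(n_k)$ with $d(\pi_k(g),\rho_k(g))\to0$ for all $g$. *Permutation stability* is defined in the same way, using symmetric groups with the normalized Hamming metric $d_H$.

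A *periodic measure* of a dynamical system is a finitely supported invariant probability measure. The system has *dense periodic measures* if these are weak-\* dense among all invariant probability measures. An action on a compact group by automorphisms satisfies the *descending chain condition* (dcc) if every descending chain of closed invariant subgroups stabilizes. A group is *LERF*, or subgroup separable, if its finitely generated subgroups are closed in the profinite topology.

We answer the following three questions negatively.

1. (Levit–Vigdorovich [LV, Question 5].) Are all finitely generated metabelian groups HS-stable? Equivalently, does every $\mathbb Z^d$-action by automorphisms of a compact abelian group with the dcc have dense periodic measures?
2. (Levit–Lubotzky [LL, §1]; see also [I].) Are all finitely generated metabelian groups permutation stable?
3. (Becker–Lubotzky–Thom [BLT, Question 8.6].) Is every amenable LERF group permutation stable?

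### Previous results

Using a criterion of Hadwin and Shulman [HS], Levit and Vigdorovich [LV] proved HS-stability for the following finitely generated groups: free metabelian groups, wreath products $A\wr\mathbb Z^d$ with $A$ abelian, the groups $BS(1,n)$, and virtually nilpotent groups. The nilpotent case is also due to Eckhardt and Shulman [ES]. Yaari [Y] proved that every $\mathbb Z$-action as in Question 1 has dense periodic measures. He deduced that every finitely generated group $M\rtimes\mathbb Z$ with $M$ abelian is HS-stable.

Permutation stability is known for virtually polycyclic groups and $BS(1,n)$ [BLT], for lamplighter groups [LL], and for free metabelian groups [I].

On the negative side, some infinitely generated metabelian groups are not HS-stable [LV, E]. There are also finitely presented, residually finite, solvable groups that are not permutation stable [BLT] or not HS-stable [E]. These examples rely on a quotient that is not residually finite. That mechanism is unavailable for finitely generated metabelian groups, which are all residually finite by a theorem of P. Hall [H].

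### New results

**Theorem A.** Let $R=\mathbb Z[z_1^{\pm1},z_2^{\pm1}]$ and
$$M=R/(z_2-1)\oplus R/(z_1-1)\oplus R/(z_1-z_2)\oplus R/(z_1-1)^2\oplus R/(z_2-1)^2 .$$
The $\mathbb Z^2$-action on the compact connected group $\widehat M$ is ergodic and satisfies the dcc, but does not have dense periodic measures. The finitely generated metabelian group $M\rtimes\mathbb Z^2$ is not HS-stable.

By Yaari's theorem, $\mathbb Z^2$ cannot be replaced by $\mathbb Z$.

**Theorem B.** There is a finitely presented, torsion-free, metabelian group of the form $M\rtimes\mathbb Z^3$ that is not HS-stable.

**Theorem C.** There is a $\mathbb Z^3$-set $\Omega$ with finitely many orbits such that the finitely generated metabelian group
$$G=\Big(\bigoplus_\Omega\mathbb Z/2\Big)\rtimes\mathbb Z^3$$
is LERF, but is neither permutation stable nor HS-stable.

**A conflict with a published statement.** Theorem 1.4 of [LL] asserts permutation stability for all permutational wreath products of finitely generated abelian groups with finitely many orbits. Theorem C shows that this is false in that generality. Our example uses orbits with different stabilizers, and it does not contradict the lamplighter or single-orbit cases. Section 7 explains why different stabilizers matter.

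### The method

Torsion points play a role here like the one they play in Malestein and Theran's work on ultrarigid frameworks [MT]. They need to exclude infinitesimal flexes of a $\mathbb Z^d$-periodic framework for all finite-index sublattices $\Lambda$ at once. They decompose over the characters of $\mathbb Z^d/\Lambda$, a reduction related to work of Power and of Connelly, Shen and Smith. A new periodic flex then yields a nontrivial *torsion point* on one subvariety of the character torus, and this subvariety does not depend on $\Lambda$. Its non-torsion points are invisible to every finite quotient.

Our obstruction also rests on an absence of torsion points. We design local equations that confine the frequency $\alpha$ of a solution to the locus $\alpha^2=2$, which is nonempty but gives no torsion point of $\mathbb R/\mathbb Z$. For this simple locus the quantitative torsion bounds of [MT] are not needed. The new difficulty is that stability concerns equations holding only approximately and on average. Theorem 2.2 shows that even then the frequency satisfies $\alpha^2=2$ *exactly*.

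Two other ingredients are standard. One is linearity testing [BLR], with its Fourier-analytic proof [BCHKS]. The other is a product identity for fractional parts, familiar from the theory of bracket polynomials [BL].

## 2. Seven equations

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$. Let $\{x\}$ be the fractional part of $x$, and $\|x\|$ the distance from $x$ to the nearest integer. We use
$$4\|x\|\le|1-e(x)|\le2\pi\|x\|. \tag{1}$$
A function on $\mathbb Z^k$ is *periodic* if it is invariant under $N\mathbb Z^k$ for some $N\ge1$. The symbols $\mathbb E$ and $\Pr$ refer to the uniform measure on a period. For a periodic $\mathbb T$-valued function $f$, put $\|f\|_1=\mathbb E\|f\|$. Throughout,
$$\theta=\sqrt2,\qquad \varepsilon_0=10^{-7}.$$

A *configuration* consists of nine functions, called *layers*:
$$U,W,S:\mathbb Z\to\mathbb T,\qquad P,P_1,P_2,Q,Q_1,Q_2:\mathbb Z^2\to\mathbb T .$$
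To each layer $F$, with domain $\mathbb Z^{r}$, we attach a surjective homomorphism $L_F:\mathbb Z^3\to\mathbb Z^{r}$.

| $F$ | $U$ | $W$ | $S$ | $P,\ Q$ | $P_1$ | $P_2$ | $Q_1$ | $Q_2$ |
|---|---|---|---|---|---|---|---|---|
| $L_F(m,n,t)$ | $m$ | $n$ | $m+n$ | $(m,n)$ | $(t,n)$ | $(m+t,n)$ | $(m,t)$ | $(m,n+t)$ |

The configurations form a compact abelian group $X$. An element $v\in\mathbb Z^3$ acts on $X$ by the automorphism $\sigma^v$ that replaces each layer $F$ by $F(\,\cdot+L_Fv)$. A configuration has finite orbit exactly when all its layers are periodic.

Given a configuration, define real numbers
$$u(m)=2\|U(m)\|\in[0,1],\qquad w(n)=2\|W(n)\|\in[0,1],$$
and seven $\mathbb T$-valued functions of $v=(m,n,t)$:
$$
\begin{aligned}
E_1&=u(m)+w(n)-S(m+n),\\
E_2&=u(m+1)-u(m)-\theta,\\
E_3&=P(m+1,n)-P(m,n)-\theta\, w(n),\\
E_4&=Q(m,n+1)-Q(m,n)-\theta\, u(m),\\
E_5&=P(m,n)+Q(m,n)-u(m)w(n),\\
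E_6&=P(m,n)+P_1(t,n)-P_2(m+t,n),\\
E_7&=Q(m,n)+Q_1(m,t)-Q_2(m,n+t).
\end{aligned}
$$
Products are computed in $\mathbb R$ and then reduced modulo $1$. The *defect* of $x\in X$ is
$$D(x)=\sum_{i=1}^7\|E_i(0)\|.$$
The function $D:X\to[0,7/2]$ is continuous and depends on finitely many coordinates. Moreover $D(\sigma^vx)=\sum_i\|E_i(v)\|$.

Let $x_*$ be the configuration
$$U(k)=W(k)=\tfrac12\{\theta k\},\qquad S(k)=\theta k,$$
$$P(m,n)=\theta m\{\theta n\},\qquad Q(m,n)=\theta n\{\theta m\},\qquad P_1=P_2=P,\qquad Q_1=Q_2=Q.$$

**Lemma 2.1.** All the $E_i$ vanish identically for $x_*$. If every coordinate of $y\in X$ is within $10^{-9}$ of the corresponding coordinate of $x_*$, then $D(\sigma^vy)\le\varepsilon_0/2$ for all $v$.

*Proof.* For $x_*$ we have $u(m)=\{\theta m\}$ and $w(n)=\{\theta n\}$. The vanishing of $E_i$ for $i\neq5$ is immediate. For $E_5$, the product
$$(\theta m-u(m))(\theta n-w(n))=2mn-\theta m\,w(n)-\theta n\,u(m)+u(m)w(n)$$
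is an integer, and so is $2mn$.

Changing each coordinate by at most $\delta$ changes $u$ and $w$ by at most $2\delta$. It therefore changes $E_1,\dots,E_7$ by at most $5\delta,4\delta,5\delta,5\delta,6\delta,3\delta,3\delta$ respectively. The total is $31\delta$, and $31\cdot10^{-9}<\varepsilon_0/2$. ∎

**Theorem 2.2 (gap theorem).** Every periodic configuration $x$ satisfies $\mathbb E_v\,D(\sigma^vx)\ge\varepsilon_0$. Hence $\int D\,d\nu\ge\varepsilon_0$ for every periodic measure $\nu$ on $X$.

The essential point is that $\varepsilon_0$ does not depend on the period.

## 3. Proof of the gap theorem

The first lemma extracts a torsion frequency.

**Lemma 3.1.** Let $f,g,h:\mathbb Z/N\to\mathbb T$ satisfy
$$\mathbb E_{m,t}\|f(m)+g(t)-h(m+t)\|\le\varepsilon .$$
Then there are $\alpha\in\frac1N\mathbb Z/\mathbb Z$ and $s,s'\in\mathbb T$ with
$$\mathbb E_m\|f(m)-\alpha m-s\|\le\sqrt{3\varepsilon},\qquad \mathbb E_t\|g(t)-\alpha t-s'\|\le\sqrt{3\varepsilon}.$$

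*Proof.* We may assume $\varepsilon<1/12$, since otherwise the bounds are trivial. For $\alpha\in\frac1N\mathbb Z/\mathbb Z$ put $\hat f(\alpha)=\mathbb E_m\,e(f(m)-\alpha m)$, and define $\hat g,\hat h$ in the same way. Let $p(\alpha)=|\hat f(\alpha)\hat g(\alpha)\hat h(\alpha)|$. Fourier inversion and (1) give
$$\sum_\alpha p(\alpha)\ge\Big|\sum_\alpha\hat f(\alpha)\hat g(\alpha)\overline{\hat h(\alpha)}\Big|=\big|\mathbb E_{m,t}\,e\big(f(m)+g(t)-h(m+t)\big)\big|\ge1-2\pi\varepsilon .$$
By Hölder's inequality and Parseval's identity, $\sum_\alpha p(\alpha)^{2/3}\le1$. So some $\alpha$ satisfies
$$p(\alpha)\ge(1-2\pi\varepsilon)^3\ge1-6\pi\varepsilon .$$
All Fourier coefficients have modulus at most $1$, so both $|\hat f(\alpha)|$ and $|\hat g(\alpha)|$ are at least $1-6\pi\varepsilon$.

Choose $s$ with $\hat f(\alpha)=|\hat f(\alpha)|e(s)$. By (1),
$$16\,\mathbb E_m\|f(m)-\alpha m-s\|^2\le\mathbb E_m|1-e(f(m)-\alpha m-s)|^2=2-2|\hat f(\alpha)|\le12\pi\varepsilon .$$
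Since $12\pi/16<3$, the Cauchy–Schwarz inequality gives the bound for $f$. The argument for $g$ is the same. ∎

The second lemma turns an approximate identity into an exact one. We use the fact that a subgroup of $\mathbb T$ whose elements all satisfy $\|x\|<1/3$ is trivial.

**Lemma 3.2.** Let $\gamma\in\mathbb Q/\mathbb Z$, and let $A,B:\mathbb Z^2\to\mathbb T$ be periodic functions of the form
$$A(m,n)=m\,a(n)+A(0,n),\qquad B(m,n)=n\,b(m)+B(m,0).$$
Put $\Phi(m,n)=A(m,n)+B(m,n)+\gamma mn$. If $\|a\|_1$, $\|b\|_1$ and $\|\Phi\|_1$ are all at most $0.01$, then $\gamma=0$.

*Proof.* Choose a common period $N$ of $A$ and $B$ with $N\gamma=0$. Then $a$ and $b$ are $N$-periodic and $Na=Nb=0$. We let all variables range over $\mathbb Z/N$.

Let $\partial_k$ be the difference operator with step $k$ in the variable $n$. Both $B$ and $\gamma mn$ are affine in $n$, so for all $k,l$,
$$\partial_k\partial_l\Phi(m,n)=m\,\partial_k\partial_la(n)+\partial_k\partial_lA(0,n).$$
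If $\partial_k\partial_la(n)\ne0$, then $\mathbb E_m\,e(\partial_k\partial_l\Phi(m,n))=0$. In that case (1) gives $\mathbb E_m\|\partial_k\partial_l\Phi(m,n)\|\ge1/(2\pi)$. Since $\|\partial_k\partial_l\Phi\|_1\le0.04$, we obtain
$$\Pr_n\big[\partial_ka(n+l)\ne\partial_ka(n)\big]\le0.08\pi<0.26\qquad\text{for all }k,l .$$
Average over $l$. For independent uniform $n,n'$, we get $\partial_ka(n)=\partial_ka(n')$ with probability greater than $0.74$. Hence for every $k$ there is $\lambda(k)\in\mathbb T$ with
$$\Pr_n\big[a(n+k)-a(n)=\lambda(k)\big]>0.74. \tag{2}$$

Because $3\cdot0.26<1$, for any $k,l$ there is an $n$ that satisfies all three equations
$$a(n+k+l)-a(n)=\lambda(k+l),\quad a(n+k+l)-a(n+l)=\lambda(k),\quad a(n+l)-a(n)=\lambda(l).$$
So $\lambda$ is a homomorphism. By (2), $0.74\,\|\lambda(k)\|\le2\|a\|_1\le0.02$ for every $k$. Therefore $\lambda=0$, and
$$\Pr_n[a(n+k)=a(n)]>0.74\qquad\text{for all }k.$$
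By symmetry, $\Pr_m[b(m+h)=b(m)]>0.74$ for all $h$.

Now fix $h$ and compute
$$
\begin{aligned}
&\Phi(m+h,n+1)-\Phi(m+h,n)-\Phi(m,n+1)+\Phi(m,n)\\
&\qquad=h\big(a(n+1)-a(n)\big)+\big(b(m+h)-b(m)\big)+\gamma h .
\end{aligned}
$$
The right side equals $\gamma h$ with probability greater than $0.74^2>1/2$. The left side has $\|\cdot\|_1$ at most $0.04$. Thus $\|\gamma h\|\le0.08$ for every $h$, and so $\gamma=0$. ∎

*Proof of Theorem 2.2.* Suppose that a configuration of period $N$ has mean defect less than $\varepsilon_0$. Then $\|E_i\|_1\le\varepsilon_0$ for every $i$. Put $\eta=2\sqrt{\varepsilon_0}$, so that
$$\varepsilon_0<\sqrt{3\varepsilon_0}<\eta<1/1500 .$$

**Step 1: a torsion frequency near $\theta$.** Apply Lemma 3.1 to $u,w,S$ modulo $1$, using $E_1$. We obtain $\alpha\in\frac1N\mathbb Z$ and $s,s'\in\mathbb R$ with
$$\mathbb E_m\|u(m)-\alpha m-s\|<\eta,\qquad\mathbb E_n\|w(n)-\alpha n-s'\|<\eta .$$
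The inequalities are strict, so we may take $s$ and $s'$ rational. The first inequality and the bound on $E_2$ give $\|\alpha-\theta\|\le2\eta+\varepsilon_0\le3\eta$. After changing $\alpha$ by an integer,
$$\alpha\in\mathbb Q,\qquad|\alpha-\theta|\le3\eta. \tag{3}$$

Let $\tilde u(m)$ be the element of $\alpha m+s+\mathbb Z$ in $(u(m)-\frac12,\,u(m)+\frac12]$. Let $\tilde w(n)$ be the element of $\alpha n+s'+\mathbb Z$ in $(w(n)-\frac12,\,w(n)+\frac12]$. These functions are $N$-periodic and rational-valued, and
$$|\tilde u|,|\tilde w|\le\tfrac32,\qquad\mathbb E|u-\tilde u|\le\eta,\qquad\mathbb E|w-\tilde w|\le\eta. \tag{4}$$

**Step 2: straightening $P$ and $Q$.** For each $n\in\mathbb Z/N$, apply Lemma 3.1 to $P(\cdot,n)$, $P_1(\cdot,n)$, $P_2(\cdot,n)$, with error $\delta_n=\mathbb E_{m,t}\|E_6(m,n,t)\|$. This gives an $N$-periodic function $\tilde P(m,n)$, affine in $m$ for each $n$, with
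$$\|P-\tilde P\|_1\le\mathbb E_n\sqrt{3\delta_n}\le\sqrt{3\varepsilon_0}\le\eta .$$
In the same way, $E_7$ gives an $N$-periodic function $\tilde Q(m,n)$, affine in $n$ for each $m$, with $\|Q-\tilde Q\|_1\le\eta$.

**Step 3: an exact equation for $\alpha$.** Define $\mathbb T$-valued functions
$$
\begin{aligned}
A(m,n)&=\tilde P(m,n)-(\alpha m+s)\tilde w(n)+\alpha sn,\\
B(m,n)&=\tilde Q(m,n)-(\alpha n+s')\tilde u(m)+\alpha s'm+ss'.
\end{aligned}
$$
They are periodic, possibly with a period larger than $N$, because $\alpha,s,s'$ and the finitely many values of $\tilde u,\tilde w$ are rational.

The function $A$ is affine in $m$, with slope
$$a(n)=\tilde P(m+1,n)-\tilde P(m,n)-\alpha\tilde w(n).$$
By Step 2, (3) and (4),
$$\|a\|_1\le2\eta+\|E_3\|_1+\mathbb E|\theta w-\alpha\tilde w|\le3\eta+\theta\eta+\tfrac32\cdot3\eta<9\eta .$$
Likewise $B$ is affine in $n$, and $E_4$ shows that its slope $b$ satisfies $\|b\|_1<9\eta$.

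The product $(\alpha m+s-\tilde u(m))(\alpha n+s'-\tilde w(n))$ is an integer. Expanding it gives
$$A(m,n)+B(m,n)+\alpha^2mn=\tilde P(m,n)+\tilde Q(m,n)-\tilde u(m)\tilde w(n)\quad\text{in }\mathbb T .$$
The right side has $\|\cdot\|_1$ at most
$$2\eta+\|E_5\|_1+\mathbb E_{m,n}|u(m)w(n)-\tilde u(m)\tilde w(n)|\le3\eta+\eta+\tfrac32\eta<9\eta .$$

Since $9\eta<0.01$, Lemma 3.2 applies with $\gamma=\alpha^2 \bmod 1$. It gives $\alpha^2\in\mathbb Z$. By (3) we have $1<\alpha^2<3$, so $\alpha^2=2$. This is impossible, because $\alpha$ is rational.

The statement about measures follows, since a periodic measure is a convex combination of uniform measures on finite orbits. ∎

## 4. Hilbert–Schmidt instability

Let $\mathbb Z^d$ act on a compact metrizable abelian group $Y$ by continuous automorphisms $\sigma^v$. It acts on the dual group $\widehat Y$ of continuous homomorphisms $Y\to\mathbb T$ by $(v\cdot\xi)(y)=\xi(\sigma^vy)$. The metabelian group $\widehat Y\rtimes\mathbb Z^d$ has multiplication
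$$(\xi,v)(\xi',v')=(\xi+v\cdot\xi',\ v+v').$$
For $z\in(\mathbb Z/N)^d$, let $\bar z$ denote its representative in $\{0,\dots,N-1\}^d$.

The link between periodic measures and HS-stability is due to [LV, Proposition A] and [ES]. We include a direct proof of the case we need.

**Proposition 4.1.** Suppose that there are a continuous function $D:Y\to\mathbb R$ and a point $y\in Y$ such that

- (a) $\int D\,d\nu\ge\varepsilon_0$ for every periodic measure $\nu$ on $Y$;
- (b) $D(\sigma^vy)\le\varepsilon_0/2$ for every $v\in\mathbb Z^d$.

Then $Y$ does not have dense periodic measures, and $\widehat Y\rtimes\mathbb Z^d$ is not HS-stable.

*Proof.* Let $\mu_N$ be the average of the point masses at $\sigma^{\bar z}y$ for $z\in(\mathbb Z/N)^d$. Then $\int D\,d\mu_N\le\varepsilon_0/2$. Any weak-\* limit point of $(\mu_N)$ is invariant, and by (a) it is not a limit of periodic measures.

Define unitary operators on $\ell^2((\mathbb Z/N)^d)$ by
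$$(\pi_N(\xi,v)f)(z)=e\big(\xi(\sigma^{\bar z}y)\big)\,f(z+v).$$
Fix $g=(\xi,v)$ and $g'$. The monomial matrices $\pi_N(g)\pi_N(g')$ and $\pi_N(gg')$ agree in every row $z$ with $\overline{z+v}=\bar z+v$. The remaining rows form a proportion $O(1/N)$. So $(\pi_N)$ is an almost homomorphism. Its normalized trace satisfies $\operatorname{tr}\pi_N(\xi,0)=\int e(\xi)\,d\mu_N$.

Suppose that there are homomorphisms $\rho_N$ with $d(\pi_N(g),\rho_N(g))\to0$ for all $g$. Diagonalize the commuting unitaries $\rho_N(\xi,0)$ simultaneously. By Pontryagin duality, there is a finitely supported probability measure $\nu_N$ on $Y$ with
$$\operatorname{tr}\rho_N(\xi,0)=\int e(\xi)\,d\nu_N\qquad\text{for all }\xi\in\widehat Y .$$
The elements $(\xi,0)$ and $(v\cdot\xi,0)$ are conjugate, so $\nu_N$ is invariant. Thus $\nu_N$ is a periodic measure.

The normalized trace is $1$-Lipschitz for $d$. Hence $\int e(\xi)\,d(\nu_N-\mu_N)\to0$ for every $\xi$. By the Stone–Weierstrass theorem, $\int D\,d(\nu_N-\mu_N)\to0$. This contradicts (a) and (b). ∎

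*Proof of Theorem A.* The dual of $M$ is the group $Y$ of five-layer configurations $(U,W,S,P,Q)$ in which $P(m,n)$ is affine in $m$ and $Q(m,n)$ is affine in $n$. The group $\mathbb Z^2$ acts through the variables $(m,n)$, as in Section 2. We apply Proposition 4.1 to $D'=\sum_{i=1}^5\|E_i(0)\|$.

The corresponding five layers of $x_*$ form a point of $Y$, and $D'$ vanishes on its orbit. This gives (b).

For (a), extend a periodic point of $Y$ to a periodic point of $X$ by setting
$$P_1(t,n)=P(t,n)-P(0,n),\quad P_2=P,\qquad Q_1(m,t)=Q(m,t)-Q(m,0),\quad Q_2=Q .$$
Then $E_6=E_7=0$. By Theorem 2.2, the mean of $D'$ over the orbit is at least $\varepsilon_0$.

It remains to check the structural claims. The module $M$ is finitely generated over the Noetherian ring $R$. Hence $M\rtimes\mathbb Z^2$ is finitely generated, and $Y$ satisfies the dcc by duality. Each summand of $M$ is free over $\mathbb Z[z_1^{\pm1}]$ or over $\mathbb Z[z_2^{\pm1}]$. So $M$ is torsion-free and has no nonzero element with a finite orbit. These two facts say that $Y$ is connected and that the action is ergodic for Haar measure. ∎

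## 5. A finitely presented example

To prove Theorem B, we impose one linear recurrence on each layer. The recurrences leave room to approximate $x_*$ uniformly, and they make the group finitely presented.

Put
$$J=10^9,\qquad\Pi_1=\{1,-1\}\subset\mathbb Z,\qquad\Pi_2=\{(1,0),(0,1),(-1,-1)\}\subset\mathbb Z^2 .$$
Let $Y\le X$ be the closed invariant subgroup in which each layer $F:\mathbb Z^r\to\mathbb T$ satisfies
$$J\,F(k)=\sum_{p\in\Pi_r}F(k+p)\qquad(k\in\mathbb Z^r). \tag{5}$$
Its dual is $M=\bigoplus_FM_F$, where
$$M_F=\mathbb Z[\mathbb Z^r]/(f_r),\qquad f_r=J-\sum_{p\in\Pi_r}z^p ,$$
and $v\in\mathbb Z^3$ acts on $M_F$ as multiplication by $z^{L_Fv}$. Let $G=M\rtimes\mathbb Z^3$. The polynomials $f_r$ are primitive, so $M$ is torsion-free by Gauss's lemma. Hence $G$ is torsion-free.

**The group $G$ is not HS-stable.** Condition (a) of Proposition 4.1 holds on $Y$ by Theorem 2.2. For (b) we use a standard rounding argument for expansive algebraic actions (compare [LS]).

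On $\ell^\infty(\mathbb Z^r,\mathbb R)$, consider the operator
$$(\Psi g)(k)=Jg(k)-\sum_{p\in\Pi_r}g(k+p).$$
It is invertible by a Neumann series, and its inverse has norm at most $1/(J-3)$. Lift a layer of $x_*$ to a function $g:\mathbb Z^r\to[0,1)$. Choose an integer-valued function $h$ with $|h-\Psi g|\le\frac12$ everywhere, and put $g'=\Psi^{-1}h$. Then $g'$ modulo $1$ satisfies (5), and
$$\sup|g'-g|\le\frac1{2(J-3)}<10^{-9}.$$
Doing this for every layer gives a point $y\in Y$, which satisfies (b) by Lemma 2.1.

**The group $G$ is finitely presented.** For $\chi\in\mathbb R^d\setminus\{0\}$, let $R_\chi$ be the subring of $\mathbb Z[\mathbb Z^d]$ spanned by the elements $v$ with $\langle\chi,v\rangle\ge0$. We use the following theorem.

> **Theorem (Bieri–Strebel [BS]).** Let $M$ be a finitely generated $\mathbb Z[\mathbb Z^d]$-module. Then $M\rtimes\mathbb Z^d$ is finitely presented if and only if, for every $\chi\ne0$, the module $M$ is finitely generated over at least one of $R_\chi$ and $R_{-\chi}$.

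Fix a layer $F$ and a nonzero $\chi\in\mathbb R^3$. Suppose that $M_F$ satisfies a relation
$$1=\sum_jc_j\,z^{L_Fv_j}\qquad\text{with }c_j\in\mathbb Z\text{ and all }\langle\chi,v_j\rangle>0, \tag{6}$$
where the sum is finite. Substituting (6) into a monomial raises its $\chi$-degree by at least $\min_j\langle\chi,v_j\rangle$. Repeated substitution therefore shows that $M_F=R_\chi\cdot1$.

If $\chi$ does not vanish on $\ker L_F$, choose $v\in\ker L_F$ with $\langle\chi,v\rangle>0$. Then $1=z^{L_Fv}$ is a relation of the form (6).

Otherwise $\chi=\chi'\circ L_F$ for a nonzero homomorphism $\chi':\mathbb Z^r\to\mathbb R$. The numbers $\chi'(p)$ for $p\in\Pi_r$ sum to zero and are not all zero, so their minimum is negative. If the minimum is attained at a unique $p_0$, then $f_r=0$ gives
$$1=Jz^{-p_0}-\sum_{p\ne p_0}z^{p-p_0}.$$
This has the form (6), because $L_F$ is surjective.

For $r=1$ the minimum is always attained uniquely. For $r=2$, write $\chi'=(a,b)$. The three values are $a$, $b$ and $-a-b$. The minimum is attained twice exactly when $(a,b)$ is a positive multiple of
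$$(-1,-1),\qquad(-1,2)\qquad\text{or}\qquad(2,-1).$$
For the five maps $L_F$ of rank two, the vector $\chi$ is respectively
$$(a,b,0),\quad(0,b,a),\quad(a,b,a),\quad(a,0,b),\quad(a,b,b).$$

So if $M$ is not finitely generated over $R_\chi$, then $\chi$ is a positive multiple of a vector with entries in $\{-1,0,2\}$ and at least one entry $-1$. Two such vectors cannot satisfy $\chi_2=-c\chi_1$ with $c>0$. Indeed, an entry $-1$ of $\chi_1$ would force $c=2$, while an entry $-1$ of $\chi_2$ would force $c=1/2$.

The Bieri–Strebel condition therefore holds. This proves Theorem B. ∎

## 6. Permutation instability

We now prove Theorem C. Let $\Omega$ be the disjoint union of $30$ copies of the domain of each of the nine layers. The group $\mathbb Z^3$ acts on the copies belonging to $F$ by translation through $L_F$. We write this action as $\omega\mapsto\omega+v$. It has $270$ orbits.

Let $Y=\mathbb F_2^{\Omega}$, with $(\sigma^vy)(\omega)=y(\omega+v)$. Its dual is $\mathbb F_2[\Omega]=\bigoplus_\Omega\mathbb F_2$, with basis $(b_\omega)$. In this section we write the pairing with values in $\mathbb F_2$, so that $b_\omega(y)=y(\omega)$. Put
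$$G=\mathbb F_2[\Omega]\rtimes\mathbb Z^3,\qquad v\,b_\omega\,v^{-1}=b_{\omega+v}.$$

Reading each block of $30$ bits as a binary expansion defines a continuous equivariant map $\iota:Y\to X$. Put $D_0=D\circ\iota$. The map $\iota$ sends periodic measures to periodic measures, so Theorem 2.2 gives
$$\int D_0\,d\nu\ge\varepsilon_0\quad\text{for every periodic measure }\nu\text{ on }Y. \tag{7}$$
Let $y\in Y$ consist of the first $30$ binary digits of every coordinate of $x_*$. Since $2^{-30}<10^{-9}$, Lemma 2.1 gives
$$D_0(\sigma^vy)\le\varepsilon_0/2\quad\text{for all }v\in\mathbb Z^3. \tag{8}$$
By Proposition 4.1, $G$ is not HS-stable.

### The group $G$ is not permutation stable

We let permutations act on the right. On the set $Z_N=(\mathbb Z/N)^3\times\mathbb F_2$, define permutations
$$(z,i)\,\varphi_N(\xi,v)=\big(z+v,\ i+\xi(\sigma^{\bar z}y)\big).$$
For $g=(\xi,v)$ and any $g'$, the permutations $\varphi_N(g)\varphi_N(g')$ and $\varphi_N(gg')$ agree at $(z,i)$ whenever $\overline{z+v}=\bar z+v$. So $(\varphi_N)$ is an almost homomorphism.

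Let $\rho$ be any action of $G$ on $Z_N$. Define $c:Z_N\to Y$ by
$$c(p)(\omega)=1\iff p\,\rho(b_\omega)\ne p .$$
The relation $vb_\omega v^{-1}=b_{\omega+v}$ gives $c(p\,\rho(v))=\sigma^vc(p)$. Hence $c$ sends the uniform measure on $Z_N$ to a periodic measure. By (7),
$$\mathbb E_p\,D_0(c(p))\ge\varepsilon_0 . \tag{9}$$

The function $D_0$ depends only on the coordinates in some finite set $\Omega_1\subset\Omega$. Call $p=(z,i)$ *good* if $\rho(b_\omega)$ and $\varphi_N(b_\omega)$ agree at $p$ for all $\omega\in\Omega_1$. If $p$ is good, then $c(p)$ agrees with $\sigma^{\bar z}y$ on $\Omega_1$, and (8) gives $D_0(c(p))\le\varepsilon_0/2$.

Since $D_0\le7/2$, inequality (9) shows that a proportion at least $\varepsilon_0/7$ of the points are not good. Therefore
$$\sum_{\omega\in\Omega_1}d_H\big(\rho(b_\omega),\varphi_N(b_\omega)\big)\ge\varepsilon_0/7$$
for every $N$ and every action $\rho$ on $Z_N$. Thus $G$ is not permutation stable.

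### The group $G$ is LERF

For ordinary wreath products of finitely generated abelian groups, this is a theorem of Alperin (see [LL, §1]). We give a proof that allows several orbits.

Write $\Gamma=\mathbb Z^3$. Let $H\le G$ be finitely generated, and let $g\notin H$. We must find a finite quotient of $G$ in which the image of $g$ lies outside the image of $H$.

Let $K$ be the image of $H$ in $\Gamma$. If the image of $g$ is not in $K$, a finite quotient of $\Gamma/K$ suffices. Otherwise, after multiplying $g$ by an element of $H$, we may assume that $g\in\mathbb F_2[\Omega]$.

Choose a finite union $\Omega_0$ of $K$-orbits such that
$$G_0=M_0\rtimes K,\qquad M_0=\mathbb F_2[\Omega_0],$$
contains $g$ and the generators of $H$. Then $G_0=M_0H$, and $V=H\cap M_0$ is a $K$-submodule that does not contain $g$.

The group $(M_0/V)\rtimes K$ is finitely generated and metabelian, hence residually finite [H]. So there is a finite-index $K$-submodule $V'$ of $M_0$ with $V\le V'$ and $g\notin V'$. The subgroup $H'=V'H$ has finite index in $G_0$ and satisfies $H'\cap M_0=V'$. In particular $g\notin H'$.

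The normal core of $H'$ in $G_0$ contains $kK$ for some $k\ge1$. It therefore contains the normal closure of $kK$ in $G_0$, which is the kernel of
$$\pi:G_0\longrightarrow\mathbb F_2[\Omega_0/kK]\rtimes(K/kK).$$
Hence $\pi(g)\notin\pi(H)$.

The subsets $K/kK\subset\Gamma/kK$ and $\Omega_0/kK\subset\Omega/kK$ are finite. Each $\Gamma$-orbit in $\Omega/kK$ can be identified with a quotient group of $\Gamma$, and all quotients of $\Gamma$ are residually finite. So we can choose $n\ge1$ such that, with $\Lambda=kK+n\Gamma$, both maps
$$K/kK\to\Gamma/\Lambda,\qquad\Omega_0/kK\to\Omega/\Lambda$$
are injective. Consider the finite quotient
$$G\longrightarrow\mathbb F_2[\Omega/\Lambda]\rtimes(\Gamma/\Lambda).$$
Its restriction to $G_0$ has the same kernel as $\pi$, so it separates $g$ from $H$. This completes the proof of Theorem C. ∎

## 7. Concluding remarks

**Invariant random subgroups.** A finitely generated amenable group is permutation stable if and only if all its invariant random subgroups are co-sofic [BLT, Theorem 1.3]. So the metabelian group in Theorem C has an invariant random subgroup that is not co-sofic.

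**Products.** The system $\mathbb F_2^\Omega$ is a finite product of full shifts over quotients of $\mathbb Z^3$. Each factor has dense periodic measures [LV]. Hence this property is not preserved by products of algebraic $\mathbb Z^3$-actions, even under the dcc.

**Why different stabilizers matter.** The method of [LL] matches the statistics of a subgroup along boxes with the statistics of a single finite conjugacy class. When the orbits have different stabilizers, such a matching need not exist. For example, in large centred squares of $\mathbb Z^2$, the events $m>0$ and $m+n>0$ each have limiting frequency $1/2$, and their joint frequency tends to $3/8$. In contrast, a periodic function of $m$ and a periodic function of $m+n$ are always independent over a period. This observation is not used in our proofs.

**What is not settled here.** Our modules are not finitely generated as abelian groups. We do not decide the HS-stability of polycyclic groups, or of the group $\mathbb Z[1/6]\rtimes\mathbb Z^2$ associated with multiplication by $2$ and $3$. We also do not decide whether every finitely *presented* metabelian group is permutation stable.
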